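\documentclass[11pt]{report}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[chapter]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\newcommand{\ot}{\mathbin{\bar\otimes}}
\newcommand{\cK}{\mathcal K}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cE}{\mathcal E}
\newcommand{\cX}{\mathcal X}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fs}{\mathfrak s}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Prob}{Prob}

\title{Tensor decompositions of II$_1$ factors\\ arising from linear groups}
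\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Gamma$ be a finitely generated linear group, over any field, with trivial amenable radical. We prove that every tensor product decomposition of $L(\Gamma)$ comes from a direct product decomposition of $\Gamma$. If $\Gamma$ is Zariski dense in a simple algebraic group of adjoint type, we also prove that all its ergodic probability measure preserving actions have prime crossed products.
\end{abstract}

\chapter{Introduction}

A basic question about a II$_1$ factor is how it can be written as a tensor product of two II$_1$ factors. When this is impossible the factor is said to be \emph{prime}. The first examples were the free group factors, treated by Popa for uncountably many generators \cite{Po83} and by Ge in the separable case \cite{Ge98}. Ozawa's solidity theorem extended these results to icc hyperbolic groups \cite{Oz03}, Ozawa and Popa described all decompositions of tensor products of such factors \cite{OP03}, and Peterson proved primeness for icc groups with positive first $\ell^2$-Betti number \cite{Pe06}. These theorems, like most of their successors, use a rank one feature of the group.

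\section{Statements of main results}

A direct product decomposition of $\Gamma$ gives a tensor decomposition of $L(\Gamma)$, and one would like to know when there are no others. Drimbe, Hoff and Ioana proved this for icc groups measure equivalent to a product of non-elementary hyperbolic groups \cite{DHI16}. Chifan, de Santiago and Sucpikarnon obtained results of the same kind for amalgamated free products and for products of wreath products \cite{CdSS17,Su19}, and \cite{CTY26} proves primeness for a wide class of relatively hyperbolic groups. In higher rank, attention has centered on lattices. Primeness for irreducible lattices is part of \cite[Problem V]{Io17}, Isono and Marrakchi studied tensor decompositions for compact actions of higher rank lattices \cite{IM19}, and the preprint \cite{OA26} classifies the finite index bimodules between factors of property (T) lattices, reducible ones included.

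We answer the question for all finitely generated linear groups with trivial amenable radical. Call a group \emph{admissible} if it is either a subgroup of $\GL_n(R)$ for a finitely generated integral domain $R$, or a discrete subgroup of a finite product of groups $\GL_n(k)$ over local fields. Every finitely generated linear group is admissible.

\begin{thm}\label{main}
Let $\Gamma$ be an admissible group with trivial amenable radical, and suppose that $L(\Gamma)=M_1\ot M_2$ for II$_1$ factors $M_1,M_2$. Then there are a decomposition $\Gamma=\Gamma_1\times\Gamma_2$, a unitary $u\in L(\Gamma)$ and $t>0$ such that
\[
M_1=uL(\Gamma_1)^tu^*\quad\text{and}\quad M_2=uL(\Gamma_2)^{1/t}u^*.
\]
\end{thm}

Lattices are a special case, but the point of the theorem is that it requires neither finite covolume nor discreteness. It applies, for instance, to thin subgroups of $\PSL_n(\Z)$ and to $\PSL_n(\Z[t])$ and $\PSL_n(\mathbb F_p[s,t])$. Amenable icc groups show that the assumption on the radical cannot be omitted. Our proof does not reach all infinitely generated linear groups; it does not cover $\PSL_n(\mathbb Q)$.

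\begin{cor}\label{upf}
A nontrivial group $\Gamma$ as in Theorem \ref{main} is a direct product $\Gamma_1\times\cdots\times\Gamma_m$ with each $L(\Gamma_i)$ a prime II$_1$ factor. Up to unitary conjugacy and amplification, the tensor decompositions of $L(\Gamma)$ are those given by partitions of $\{1,\ldots,m\}$.
\end{cor}

The method also applies to crossed products, with no restriction on the action beyond ergodicity.

\begin{thm}\label{crossed}
Let $\Gamma$ be a nontrivial admissible group with trivial amenable radical. Assume that every nontrivial subgroup whose normalizer has finite index has trivial centralizer. Then $L^\infty(T)\rtimes\Gamma$ is prime for every ergodic measure preserving action on a standard probability space $T$.

The assumptions hold for every finitely generated Zariski dense subgroup of a connected simple algebraic group of adjoint type over an algebraically closed field.
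\end{thm}

The plan of the proof loosely resembles that of \cite{CdSS17,Su19}. There, commutation with one tensor factor pushes the other into the core of an amalgam, and the direct product is then recovered by comparing the tensor factors with algebras of subgroups. Here the role of the core is played by a stabilizer at infinity in a compactification of $\PGL_n$. A tensor factor cannot be pushed into a subgroup of $\Gamma$ in this way, but it acquires a \emph{model} over smaller projective groups. We choose a model of least complexity and pull it back along the comultiplication. Minimality then forces each simple factor of the model to belong to just one of $M_1,M_2$. This yields Theorem \ref{comult}, and the chain condition on centralizers produces the subgroups.

Several ideas are borrowed. In rank one our descent to smaller groups, with its use of exactness, is Ozawa's argument \cite{Oz03}, and boundary pieces of higher rank groups appear in \cite{BIP18}. The alternative between bounded and unbounded subalgebras is modeled on \cite{Po03,BDV18}. The comultiplication comes from \cite{PV09} and was applied to tensor decompositions in \cite{DHI16}. The valuations in Proposition \ref{base} are those of \cite{AS82,GHW05}. The compactification is a version, by seminorms as in \cite{Be90}, of the wonderful compactification \cite{DP83}. The chain condition on centralizers was used to study inner amenability of linear groups in \cite{TD14}.

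\chapter{Von Neumann Algebras and Bimodules}

Hilbert spaces and preduals are separable, apart from ultrapowers along a fixed free ultrafilter $\omega$ on $\mathbb N$. Throughout, $\Gamma$ is an icc admissible group, $\Gamma\curvearrowright A=L^\infty(T)$ is ergodic and trace preserving, and
\[
M=A\rtimes\Gamma .
\]
This is a II$_1$ factor, equal to $L(\Gamma)$ when $A=\C$. In a decomposition $M=M_1\ot M_2$, both $M_i$ are II$_1$ factors.

\section{Intertwining techniques}

For subalgebras $P,Q\subset M$ one writes $P\prec Q$ if there is no sequence $x_m\in\cU(P)$ with $\|E_Q(ax_mb)\|_2\to0$ for all $a,b\in M$ \cite{Po03}. We need the following results.

\begin{thm}\label{known}
\begin{enumerate}
\item \cite[Lemma 3.5]{Va08} If $P\prec Q$, then $Q'\cap M\prec P'\cap M$.
\item \cite[Proposition 12]{OP03} Let $M=M_1\ot M_2$, and let $Q\prec M_2$ be a II$_1$ subfactor such that $Q'\cap M$ is a factor. Then $uQu^*\subset M_2^{1/t}$ for some unitary $u$ and some decomposition $M=M_1^t\ot M_2^{1/t}$.
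\item \cite{GK96} If $M_1\subset Q\subset M_1\ot M_2$, then $Q=M_1\ot(Q\cap M_2)$.
\item \cite[Proposition 6]{HPV10} Let $P\subset M$ be regular. There are projections $z(\Sigma)\in M$, indexed by the subgroups of $\Gamma$, such that $z(\Sigma)\ne0$ exactly when $P\prec A\rtimes\Sigma$, and
\[
z(g\Sigma g^{-1})=u_gz(\Sigma)u_g^*,\qquad z(\Sigma\cap\Sigma')=z(\Sigma)z(\Sigma').
\]
\end{enumerate}
\end{thm}

\section{Exactness}

For commuting unital C$^*$-algebras $B,C$ on a Hilbert space, write $B\perp C$ if multiplication extends to $B\otimes_{\min}C$. The next statement is Kirchberg's theorem that exact algebras have property C and are locally reflexive.

\begin{thm}[{\cite[Chapter 9]{BO08}}]\label{exact}
Let $C$ be a unital exact C$^*$-algebra. For every representation $\pi$ of a unital $C\otimes_{\min}B$ we have $\pi(C)''\perp\pi(B)''$. Moreover, the inclusion of any finite dimensional operator system in $C^{**}$ is a point-ultraweak limit of contractive completely positive maps into $C$.
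\end{thm}

Fix a countable $\Gamma$-invariant subgroup $U\subset\cU(A)$ generating $A$, and put $\tilde\Gamma=U\rtimes\Gamma$, with quotient map $\gamma\mapsto\bar\gamma$. Linear groups are exact \cite{GHW05}, so $\tilde\Gamma$ is exact. Its natural representation in $M$ generates $M$. This representation is induced from $U$, so it is \emph{tempered}, that is, weakly contained in the regular representation $\lambda$.

Suppose that $M$ acts normally on a Hilbert space and commutes with an algebra $B$. Let $\rho$ be a tempered representation of a subgroup $\Sigma\le\Gamma$. As $U$ is amenable, $\rho$ is also tempered on $U\rtimes\Sigma$. Fell's absorption principle therefore gives
\begin{equation}\label{fell}
\Big\|\sum_\gamma b_\gamma\gamma\otimes\rho(\bar\gamma)\Big\|\le\Big\|\sum_\gamma b_\gamma\otimes\lambda(\gamma)\Big\|_{\min}
\end{equation}
for finite sums over $\gamma\in U\rtimes\Sigma$ with $b_\gamma\in B$.

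\section{Bimodules and the comultiplication}

We write $\subset_w$ for weak containment. A bimodule over a II$_1$ factor $P$ is \emph{weakly coarse} if it is weakly contained in $L^2(P)\otimes L^2(P)$. If such a bimodule has a nonzero central vector, then $P$ is amenable.

\begin{lem}\label{bimod}
Let $M=M_1\ot M_2$.
\begin{enumerate}
\item If $\eta$ is an $M_2$-central vector in an $M$-bimodule, then $\overline{M\eta M}\cong\overline{M_1\eta M_1}\otimes L^2(M_2)$.
\item If $\cK_1$ and $\cH_1\neq0$ are $M_1$-bimodules and $\cK_1$ is weakly coarse, then $\cK_1\otimes L^2(M_2)\subset_w\cH_1\otimes L^2(M_2)$ as $M$-bimodules.
\end{enumerate}
\end{lem}

\begin{proof}
(1) For $M_2$-central vectors $\zeta,\zeta'$, the functional $y\mapsto\langle\zeta y,\zeta'\rangle$ on $M_2$ is tracial. Hence $\zeta\otimes y\mapsto\zeta y$ is isometric.

(2) The algebra $M_1\odot M_1^{\rm op}$ is simple, so it acts faithfully on $\cH_1$. Since the minimal norm is the least C$^*$-norm, $\cK_1\subset_w\cH_1$. Thus the state of a unit vector $\eta\in\cK_1$ is a pointwise limit of states of vectors $\eta_i\in\cH_1^{\oplus\infty}$. Passing to convex combinations, we may assume that the restrictions to $M_1$ and $M_1^{\rm op}$ converge in norm. The states of $\eta_i\otimes\hat1$ then converge to that of $\eta\otimes\hat1$ in norm on $M$ and on $M^{\rm op}$, and pointwise on $(M_1\odot M_2)\odot(M_1\odot M_2)^{\rm op}$. By Kaplansky's theorem they converge pointwise on $M\odot M^{\rm op}$.
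\end{proof}

For a unitary representation $\pi$ of $\Gamma$ on $H_\pi$, let $\cH(\pi)=L^2(M)\otimes H_\pi$. Here $au_g$ acts on the left by $au_g\otimes\pi(g)$, and the right action is on the first leg. One has $\cH(\pi)\otimes_M\cH(\pi')\cong\cH(\pi\otimes\pi')$.

Let $\Delta:M\to M\ot M$ be given by $\Delta(au_g)=au_g\otimes u_g$. For an $M$-bimodule $\cH$, let $D(\cH)$ be $L^2(M)\otimes\cH$ with both actions given through $\Delta$. Let $\Ad\cH$ be the representation $\zeta\mapsto u_g\zeta u_g^*$ of $\Gamma$. The map $au_g\otimes\zeta\mapsto au_g\otimes\zeta u_g^*$ identifies $D(\cH)$ with $\cH(\Ad\cH)$.

\begin{lem}\label{double}
Let $M=M_1\ot M_2$, let $\eta\in D(\cH)$ be a nonzero $M_2$-central vector, and put $\cK=\overline{M\eta M}$ and $\pi=\Ad\cK$. Then $\cH(\pi^{\otimes d})$ has a nonzero $M_2$-central vector for every $d\ge1$.
\end{lem}

\begin{proof}
Let $e$ be the projection onto $\cK$. The formula $au_g\otimes\zeta\mapsto au_g\otimes e(u_g\otimes\zeta)$ defines a bimodular contraction $D(\cH)\to D(\cK)$. Write $\eta=\sum_{i,g}a_iu_g\otimes\zeta_{i,g}$, where $(a_i)\subset A$ is an orthonormal basis of $L^2(A)$. If the image of $\eta$ were zero, every $e(u_g\otimes\zeta_{i,g})$ would vanish. This would give $\eta=e\eta=\sum a_ie(u_g\otimes\zeta_{i,g})=0$.

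So the claim holds for $d=1$, and $\cH(\pi)$ contains some $\cH_1\otimes L^2(M_2)$ with $\cH_1\ne0$. The Connes tensor powers of $\cH_1$ over the factor $M_1$ are nonzero, which gives the general case.
\end{proof}

\chapter{Amenable Actions of Linear Groups}

\section{Amenable Borel actions}

Let $\Lambda$ be a countable group. A \emph{$\Lambda$-space} is a standard Borel space with a Borel action of $\Lambda$. Measures carry the total variation norm. Given a Borel cocycle $\alpha:\Lambda\times X\to G$ and a Borel $G$-space $Z$, we always let $\Lambda$ act on $X\times Z$ by $a(x,z)=(ax,\alpha(a,x)z)$.

\begin{definition}
A $\Lambda$-space $Z$ is \emph{amenable} if for all $\nu\in\Prob(Z)$, finite $F\subset\Lambda$ and $\varepsilon>0$ there is a Borel map $p:Z\to\Prob(\Lambda)$ such that $\int\|ap(z)-p(az)\|\,d\nu<\varepsilon$ for $a\in F$.
\end{definition}

Borel maps $\theta_m:Z\to\Prob(Z')$ are \emph{asymptotically equivariant} if $\|a\theta_m(z)-\theta_m(az)\|\to0$ for all $a,z$. Here is our source of such maps. Let a Polish group $G$ act on $Z'$, let $B\le G$ be closed, and let $\mu_m\in\Prob(Z')$ satisfy $\|b\mu_m-\mu_m\|\to0$ for all $b\in B$. For a Borel section $s:G/B\to G$, the maps
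\begin{equation}\label{section}
\theta_m(w)=s(w)\mu_m,\qquad w\in G/B,
\end{equation}
are asymptotically $G$-equivariant. The following facts are standard.

\begin{lem}\label{amen}
Let $Z$ be a $\Lambda$-space.
\begin{enumerate}
\item If there are asymptotically equivariant maps $Z\to\Prob(Z')$ with $Z'$ amenable, then $Z$ is amenable.
\item $Z$ is amenable if the fibers of an invariant Borel map to a standard Borel space are amenable. It is also amenable if the fibers of an equivariant Borel map to a countable $\Lambda$-set are amenable for their stabilizers.
\item Amenability is preserved by products of actions and by extending the acting group by an amenable kernel. If $\Lambda$ is discrete in a second countable locally compact group $G$ and $B\le G$ is closed and amenable, then $G/B$ is amenable.
\item Let $Z$ be amenable, and let $\pi$ be a unitary representation of $\Lambda$ with a covariant spectral measure on $Z$. If a C$^*$-algebra $B$ commutes with both, then $\pi$ and $B$ define a representation of $C_r^*(\Lambda)\otimes_{\min}B$.
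\end{enumerate}
\end{lem}

\begin{proof}
(1) Take $m$ large, choose $p'$ on $Z'$ for the measure $\int\theta_m\,d\nu$, and put $p(z)=\int p'\,d\theta_m(z)$.

(2) There is a sequence of Borel maps $Z\to\Prob(\Lambda)$ which is $L^1$-dense for every probability measure. Disintegrate $\nu$, and on each fiber use the first map in the sequence that works. For the second assertion, transport maps between fibers by coset representatives.

(3) For products use the product of the two maps $p$. For an amenable kernel, compose $p$ with the maps \eqref{section} given by its F\o lner sets. Finally, $G$ is an amenable $\Lambda$-space because it has a Borel fundamental domain, so (1) and \eqref{section} apply to $G/B$.

(4) The isometry $S\xi=\sum_g p(\cdot)(g)^{1/2}\xi\otimes\delta_g$ commutes with $B$. The number $\|(\pi(a)\otimes\lambda(a))S\xi-S\pi(a)\xi\|^2$ is at most the integral of $\|ap(z)-p(az)\|$ against the spectral measure of $\xi$. Hence $\|\sum b_a\pi(a)\|\le\|\sum b_a\pi(a)\otimes\lambda(a)\|$, and Fell's principle applies.
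\end{proof}

\section{Linear groups}

A \emph{basic group} is a Polish group $G=\PGL_n(k)$ with $n\ge2$, where either $k=\C$, or $k$ is complete for a discrete valuation whose residue field is finitely generated over its prime field. Put $K=\mathrm{PU}(n)$ in the first case. In the second put $K=\PGL_n(O)$, where $O$ is the valuation ring. Let $V=G/K$, with an invariant measure. For $k\ne\C$ the subgroup $K$ is open, though possibly not compact, and $V$ is the countable set of homothety classes of lattices in $k^n$.

A subset of $G$ is \emph{small} if it lies in $CKC$ for a compact set $C$. Every point has a small neighborhood.

For a finite, possibly empty, product $G=\prod_{j\in J}G_j$ of basic groups $G_j=\PGL_{n_j}(k_j)$, put
\[
K=\prod_{j\in J} K_j,\qquad V_S=\prod_{j\in S}V_j\quad(S\subset J),\qquad V=V_J,\qquad c(G)=\sum_{j\in J}3^{n_j}.
\]

\begin{prop}\label{base}
Every admissible group $\Gamma$ has a homomorphism to a finite product $G$ of basic groups such that $V$ is an amenable $\Gamma$-space.
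\end{prop}

\begin{proof}
For discrete groups over local fields, use the closed embeddings $\GL_n(k)\subset\PGL_{n+1}(k)$ and $\mathbb R\subset\C$, together with Lemma \ref{amen}(3).

Otherwise, restriction of scalars lets us assume $\Gamma\le\SL_n(R_0[1/f])$, where $R_0$ is $\Z[t_1,\ldots,t_d]$ or $\mathbb F_p[t_1,\ldots,t_d]$ and $d\geq1$. Take one basic group for the total degree valuation and one for each prime factor of $f$. Let $\Sigma$ be the stabilizer of a point in the countable product of the corresponding spaces $V_j$. The matrix entries of $\Sigma$ are bounded for all these valuations. Hence, for some $e$ and $D$, they lie in
\[
f^{-e}\{q\in R_0:\deg q\le D\}.
\]
In characteristic $p$ this makes $\Sigma$ finite, and Lemma \ref{amen}(2) applies.

In characteristic zero add the factor $\PGL_n(\C)$, using evaluation at a point $w\in\C^d$ with $f(w)\ne0$. Let $\mathcal J$ be the algebra of jets of order $D$ at $w$. The displayed set maps injectively onto a discrete subset of $\mathcal J$, so $\Sigma$ is a discrete subgroup of $\SL_n(\mathcal J)$. The latter group acts transitively on $\PGL_n(\C)/\mathrm{PU}(n)$, and its stabilizers are compact extensions of nilpotent groups. Apply Lemma \ref{amen}(3) and (2).
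\end{proof}

\chapter{A Compactification of $\PGL_n$}

We use the following standard facts \cite{Ef65,Ke95}. Stabilizers of Borel actions of Polish groups are closed. If a Polish group acts continuously on a Polish space with locally closed orbits, then the orbit maps are open onto the orbits, and the orbit space is standard Borel and has a Borel section. We also use that, over a complete separable field $k$ with a nontrivial absolute value, the orbits of the $k$-points of an algebraic group on the $k$-points of a variety are locally closed \cite{GGM14,BDL17}.

\begin{prop}\label{boundary}
Let $G=\PGL_n(k)$ be basic. There is a compact metrizable $G\times G$-space $\overline G$ containing $G$ as an invariant subspace, with $(a,b)g=agb^{-1}$, such that $\overline G\setminus G$ is a countable union of invariant Borel sets $Z$, each having the following structure.
\begin{enumerate}
\item There is a Polish group $G^+$ with an open normal subgroup $G'$ of finite index, such that $G'$ is a finite product of basic groups and $c(G')\le3^{n-1}$.
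\item There are standard Borel $G$-spaces $Z_\ell,Z_r$, with Borel cocycles $\kappa_\ell,\kappa_r$ into $G^+$, and a Borel map $Z\to Z_\ell\times G^+\times Z_r$ which is equivariant for
\[
(a,b)(u,h,w)=\big(au,\ \kappa_\ell(a,u)\,h\,\kappa_r(b,w)^{-1},\ bw\big).
\]
\item Let $X$ be a $\Lambda$-space with a Borel cocycle into $G$. If $X\times V$ is amenable, then so is $X\times Z_\ell\times G^+/K'$, where $K'$ is the distinguished subgroup of $G'$.
\end{enumerate}
\end{prop}

Over a local field, $Z_\ell$ and $Z_r$ can be taken to be flag varieties, and $G'$ a Levi subgroup modulo its center. The extra work below is needed for infinite residue fields.

\begin{proof}
\emph{Step 1: the space.} For $1\le r\le n$ let $E_r=\operatorname{End}(\wedge^rk^n)$. Consider the seminorms on the dual $E_r^*$ whose maximum on the standard basis is $1$. They form a compact metrizable space under pointwise convergence, and $G\times G$ acts continuously on it by translating and renormalizing. Send $g\in G$ to the tuple of normalized seminorms $f\mapsto|f(\wedge^rg)|$, and let $\overline G$ be the closure of the image. Testing on the forms in $E_1^*$ which vanish at $g$ shows that this is a topological embedding.

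For $z\in\overline G$ let $\cE_r\subset E_r$ be the annihilator of the kernel of the $r$th seminorm. If $k=\C$, these are lines and they determine $z$; in this case let $\cX=\prod_r\mathbb P(E_r)$. If $k\ne\C$, the seminorms are ultrametric with values in $|k|$, so each has the form $f\mapsto\max_{T\in L_r}|f(T)|$ for a lattice $L_r\subset\cE_r$. In this case let $\cX$ be the set of tuples of homothety classes of nonzero finitely generated $O$-submodules of the $E_r$. It is a finite union of homogeneous spaces of $\prod_r\GL(E_r)$, hence a Polish space, and it is a covering space of a union of products of Grassmannians.

In both cases $\cX$ injects continuously into the space of tuples of seminorms. So $\overline G$ is identified with an invariant Borel subset of $\cX$. The orbits of $G\times G$, $G\times1$ and $1\times G$ in $\cX$ are locally closed, because each is open in the preimage of the corresponding orbit in the Grassmannians. All three orbit spaces are therefore standard.

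\emph{Step 2: the algebra of a point.} Let $\tilde k$ be the field of bounded sequences in $k$ modulo those tending to zero along $\omega$. For a finite extension $L/k$, the ring $\tilde k\otimes_kL$ is the field obtained in the same way from $L$. Hence $\tilde k\otimes_k\bar k$ is a field.

Write $z=\lim g_m$ and take Cartan decompositions of the $g_m$, with diagonal entries in decreasing order of absolute value. Cut $\{1,\ldots,n\}$ into blocks at those places $0=d_0<\cdots<d_s=n$ where the ratio of consecutive entries tends to zero along $\omega$. We find $c,c'\in\GL_n(\tilde k)$ such that the seminorms of $z$ are proportional to $f\mapsto|f(z_r)|$, where
\[
z_r=(\wedge^rc)\,e_r\,(\wedge^rc')^{-1}.
\]
Here, for $d_{i-1}<r\le d_i$, the operator $e_r$ is the coordinate projection onto the basis vectors of $\wedge^r$ indexed by the sets $I$ with $\{1,\ldots,d_{i-1}\}\subset I\subset\{1,\ldots,d_i\}$. The element $z_r$ lies in $\cE_r\otimes\tilde k$, and its coordinates in a basis of $\cE_r$ are linearly independent over $k$.

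Let $\mathfrak b$ be the algebra of pairs $(p,q)$ with $p$ block upper triangular, $q$ block lower triangular, and equal diagonal blocks. Let $\partial_r(p)$ denote the derivation of $\wedge^r$ induced by $p$. Over any field,
\[
(p,q)\in\mathfrak b\iff\partial_r(p)e_r=e_r\partial_r(q)\text{ for all }r.
\]
For invertible $p,q$ this is also equivalent to $(\wedge^rp)e_r=e_r(\wedge^rq)$ for all $r$. Indeed, in both cases the equations for $r=d_i$ give triangularity, those for $r=d_{i-1}+1$ give equality of the blocks by induction, and the converse is immediate. Define
\[
\fa=\{(a,b)\in M_n(k)^2:\partial_r(a)T=T\partial_r(b)\text{ for all }r\text{ and }T\in\cE_r\}.
\]
This depends on $z$ in a Borel and equivariant way. By linear independence of the coordinates of $z_r$, it is the intersection of $M_n(k)^2$ with the conjugate of $\mathfrak b$ by $(c,c')$. In particular it is an algebra. Working over $\tilde k\otimes_k\bar k$ we also obtain:
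\begin{equation}\label{fix}
\text{every element of $\GL_n(\bar k)^2$ which fixes all $\cE_r$ pointwise lies in $\fa\otimes\bar k$.}
\end{equation}

Let $\fa_\ell,\fa_r\subset M_n(k)$ be the two projections of $\fa$. Both projections have nilpotent kernel. Suppose that $\fa_\ell=M_n(k)$. Then there is only one block, and conjugation by the invertible matrix $z_1$ preserves $M_n(k)$. So $z_1$ is proportional to a matrix over $k$, and $z\in G$.

\emph{Step 3: proof of (1) and (2).} Let $z\notin G$. For some finite extension $k'/k$, the quotient of $\fa\otimes k'$ by its radical is $\fs=\prod_iM_{m_i}(k')$. By Step 2 we have $\sum m_i\le n$ and $m_i<n$ for all $i$. The field $\bar k$ is a countable union of finite extensions: this follows from Krasner's lemma and, in characteristic $p$, from $[k:k^p]<\infty$. So countably many choices of $(k',\fs)$ suffice.

Fix one choice and let $Z$ be the set of points $z\notin G$ for which it works. Put $G^+=\Aut_{k'}(\fs)$ and $G'=\prod_{m_i\ge2}\PGL_{m_i}(k')$. Since $3^a+3^b\le3^{a+b-1}$ for $a,b\ge2$, we have $c(G')\le3^{n-1}$.

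Consider the Polish space of pairs $(\mathfrak c,\psi)$, where $\mathfrak c\subset M_n(k)$ is a subalgebra and $\psi:\mathfrak c\otimes k'\to\fs$ is a surjective homomorphism with nilpotent kernel. The $G^+$-orbits are the nonempty fibers over $\mathfrak c$, so they are closed. Hence the set of $\mathfrak c$ which occur is Borel, as is $Z$, and there is a Borel choice $\psi_{\mathfrak c}$. Define $\kappa(a,\mathfrak c)\in G^+$ and $h(z)\in G^+$ by
\[
\psi_{a\mathfrak ca^{-1}}\circ\Ad a=\kappa(a,\mathfrak c)\circ\psi_{\mathfrak c},\qquad
\psi_{\fa_\ell}\circ\mathrm{pr}_\ell=h(z)\circ\psi_{\fa_r}\circ\mathrm{pr}_r .
\]
Put $Z_\ell=Z/(1\times G)$ and $Z_r=Z/(G\times1)$. The algebra $\fa_\ell$ depends only on the class of $z$ in $Z_\ell$, and similarly for $\fa_r$. So $\kappa$ defines cocycles $\kappa_\ell,\kappa_r$. The two quotient maps and $h$ give (2).

\emph{Step 4: proof of (3).} Each fiber of $Z_\ell\times G^+/K'\to Z/(G\times G)$ is a countable union of $G$-orbits $G/B$. For $k\ne\C$ this holds because $G^+/K'$ is countable. For $k=\C$ it holds because the stabilizer of a point of $Z_\ell$ is a parabolic subgroup, which maps onto $G'$ with solvable kernel. By Lemma \ref{amen}(1), (2) and formula \eqref{section}, it suffices to find asymptotically $B$-invariant probability measures on $V$. When $k=\C$ the group $B$ is amenable and we are done. Assume $k\ne\C$.

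Take $z\in Z$ over the point of $Z_\ell$ under consideration. Let $\mathbf H\le\GL_n(\bar k)^2$ be the algebraic group preserving all $\cE_r\otimes\bar k$. It normalizes $\fa\otimes\bar k$, so there is a morphism
\[
\rho:\mathbf H\to\prod_r\PGL(\cE_r\otimes\bar k)\times\Aut(\fs\otimes_{k'}\bar k).
\]
By \eqref{fix}, the commutator subgroup of $\ker\rho$ consists of units of $\fa\otimes\bar k$ which are central modulo the radical. So $\ker\rho$ is solvable.

The group $B$ is the image, under the first projection, of a subgroup $\tilde B\le\mathbf H\cap\GL_n(k)^2$ which fixes the classes of the lattices $L_r$ and a point of $G^+/K'$. Thus $\rho(\tilde B)$ is bounded, meaning that all regular functions are bounded on it. Let $B_0=\tilde B\cap\mathbf H^\circ$, a subgroup of finite index.

Let $Q$ be a composition factor of $\bar k^n$ for the first projection of $\mathbf H^\circ$, and let $\rho_Q:\mathbf H^\circ\to\PGL(Q)$ be the action on it. By the Lie--Kolchin theorem, $\rho_Q$ is trivial on the connected solvable normal subgroup $(\ker\rho)^\circ$. Therefore $(\rho,\rho_Q)(\mathbf H^\circ)\to\rho(\mathbf H^\circ)$ has finite kernel, and it is a finite morphism. Regular functions on its source are integral over those on its target, so $\rho_Q(B_0)$ is bounded.

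Pass to a finite extension $k''$ over which the composition series is defined. Ramify further, so that the diagonal blocks of elements of $B_0$ can be rescaled to have determinant of absolute value one. For each $Q$, all these rescaled blocks form a bounded group, which preserves a lattice. In a suitable basis, then, $B_0$ acts by block upper triangular matrices whose $i$th diagonal block preserves a lattice $L^i$ up to homothety.

Let $\varpi$ be a uniformizer of $k''$, and put $L(t)=\bigoplus_i\varpi^{t_i}L^i$ for integer vectors $t$. For each $b\in B_0$ there is an integer vector $t(b)$ such that $bL(t)=L(t+t(b))$ whenever all differences $t_{i+1}-t_i$ are large enough. Hence the uniform measures on
\[
\{L(t):3im\le t_i\le(3i+1)m\text{ for all }i\}
\]
are asymptotically $B_0$-invariant as $m\to\infty$. Push them to $V$ by the equivariant map $L\mapsto[L\cap k^n]$, and average over representatives of $\tilde B/B_0$.
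\end{proof}

\chapter{Main Results}

\section{Models of II$_1$ factors}

In this section $\Lambda=\Lambda_0\times\Lambda_1$, where $\Lambda_0,\Lambda_1$ are finite powers of $\tilde\Gamma$, and $N=N_0\ot N_1$ is the corresponding tensor power of $M$. We allow $\Lambda_0$ to be trivial.

A unitary representation of $\Lambda$ has a largest subrepresentation which extends normally to $N$. We let $N$ act by this extension, and by zero on the complement. This action lies in the von Neumann algebra generated by $\Lambda$, and intertwiners of representations of $\Lambda$ respect it.

For a representation $(\ell,r)$ of $\Lambda\times\Lambda$ on $\cK$ we obtain in this way a left and a right action of $N$, where $r(b)$ corresponds to right multiplication by $b^{-1}$. The subspace $\cK_{\rm nor}$ on which both actions are unital is an $N$-bimodule. \emph{Central vectors are always understood to lie in $\cK_{\rm nor}$.}

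\begin{definition}
A subfactor $P\subset N$ is \emph{controlled} if, in every normal representation of $N$ and for every von Neumann algebra $B$ commuting with $N$,
\[
N_1\perp(N_0\vee B)\quad\Longrightarrow\quad P\perp B.
\]
\end{definition}

\begin{definition}
Let $G$ be a Polish group. A \emph{$G$-system} consists of $\Lambda$-spaces $X,Y$ with Borel cocycles $\alpha,\beta$ into $G$, a unitary representation $(\ell,r)$ of $\Lambda\times\Lambda$ on $\cK$, and a spectral measure on $X\times G\times Y$ which is covariant for
\[
(a,b)(x,g,y)=\big(ax,\ \alpha(a,x)\,g\,\beta(b,y)^{-1},\ by\big).
\]
We require that $\Lambda_0$ act trivially on $X$ and that $\alpha$ be trivial on $\Lambda_0\times X$.

A \emph{model} of a II$_1$ factor $P$ is a controlled embedding $P\subset N$ together with a $G$-system, for a finite product $G=\prod_{j\in J}G_j$ of basic groups, such that $\cK$ has a nonzero $P$-central vector and $X\times V$ is an amenable $\Lambda_1$-space. Its \emph{complexity} is $c(G)$.
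\end{definition}

A model of $P$ is also a model of each subfactor of $P$. We write $\mu_\eta$ for the scalar spectral measure of a vector $\eta$. Let $\cL$ be the von Neumann algebra generated by $\ell(\Lambda)$ and the functions on $X$, and let $\cR$ be generated by $r(\Lambda)$ and the functions on $Y$. These two algebras commute.

For $S\subset J$ let $\sigma_S$ be the representation of $G$ on $L^2(V_S)$. On $\cK\otimes L^2(V_S)$ we consider two representations of $\Lambda\times\Lambda$:
\begin{align*}
\cK^S:&\qquad(\ell(a)\otimes1)\,\sigma_S(\alpha(a,x)),\qquad r(b)\otimes1;\\
\cK_S:&\qquad\ell(a)\otimes1,\qquad(r(b)\otimes1)\,\sigma_S(\beta(b,y)).
\end{align*}
Operator valued functions of $(x,g,y)$ act through the spectral measure. By covariance, the unitary $W_S=\sigma_S(g)$ is an isomorphism $\cK_S\to\cK^S$. Note that the left action on $\cK^S$ lies in $\cL\ot\mathcal B(L^2(V_S))$.

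\begin{lem}\label{models}
\begin{enumerate}
\item $M$ has a model.
\item If $P,P'$ have models with groups $G,G'$, then $P\ot P'$ has a model with group $G\times G'$.
\item If $\cK$ is a model of $M$ with embedding $\iota$, then $L^2(M)\otimes\cK$ is a model of $M$ with the same group and with embedding $(\mathrm{id}\otimes\iota)\Delta$.
\item If $\cK$ is a model of $P$ and $\cK^S$ has a nonzero $P$-central vector, then $\cK^S$ is a model of $P$ with group $\prod_{j\notin S}G_j$.
\item If $\cK$ is a model of $P$, then $(\cK^J)_{\rm nor}$ is a weakly coarse $P$-bimodule.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Take $\Lambda=\Lambda_1=\tilde\Gamma$ and $\cK=L^2(M)$, with $X$ and $Y$ points. Let $\alpha=\beta$ come from Proposition \ref{base}, and place $L^2(A)u_g$ at the image of $g$ in $G$. Amenability follows from Lemma \ref{amen}(3).

(2) Take the product system. Only control needs proof. Suppose that $(N_1\ot N_1')\perp(N_0\vee N_0'\vee B)$, where primes refer to the second model. Theorem \ref{exact} for $C_r^*(\Lambda_1)$ gives $N_1\perp(N_0\vee N'\vee B)$, and hence $P\perp(N'\vee B)$. Similarly $P'\perp B$. Therefore $(P\otimes_{\min}P')\otimes_{\min}B$ acts continuously.

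Let $x_i\in P\ot P'$ and $b_i\in B$ be finitely many elements. Apply local reflexivity of $C_r^*(\Lambda)\otimes_{\min}C_r^*(\Lambda')$, and compose with $E_P\otimes E_{P'}$. We obtain complete contractions $\phi_m$ from the span of the $x_i$ into $P\otimes_{\min}P'$ such that $\phi_m(x_i)\to x_i$ ultraweakly. Thus
\[
\Big\|\sum x_ib_i\Big\|\le\sup_m\Big\|\sum\phi_m(x_i)b_i\Big\|\le\Big\|\sum x_i\otimes b_i\Big\|_{\min}.
\]

(3) Add the new copy of $\tilde\Gamma$ to $\Lambda_0$, with trivial actions and cocycles on $X$ and $Y$. If $\xi$ is central, so is $\hat1\otimes\xi$. Suppose that $N_1\perp(M\vee N_0\vee B)$, where $M$ denotes the new copy. Then $\iota(L(\Gamma))\perp(M\vee B)$. By \eqref{fell}, the unitaries $\gamma\,\iota(u_{\bar\gamma})$ and the algebra $B$ define a representation of $C_r^*(\tilde\Gamma)\otimes_{\min}B$. Theorem \ref{exact} now gives $(\mathrm{id}\otimes\iota)\Delta(M)\perp B$.

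(4) Replace $X$ by $X\times V_S$, letting functions on $V_S$ act on the second leg, and forget the coordinates $g_j$ with $j\in S$. The space required to be amenable is again $X\times V$.

(5) On $\cK^J$ the left action of $\Lambda_1$ is covariant over $X\times V$. The left action of $\Lambda_0$ and the right action of $\Lambda$ commute with it and with the functions on $X\times V$. Apply Lemma \ref{amen}(4), restrict to $(\cK^J)_{\rm nor}$, and use Theorem \ref{exact}. By control, the left action of $P$ is $\perp$ to the right action of $N$.
\end{proof}

A bounded family $(\eta_i)$ in a model is \emph{equicontinuous} if $\sup_i\|T_m\eta_i\|\to0$ for every bounded sequence $T_m$, in $\cL$ or in $\cR$, which tends strongly to zero. It is \emph{$j$-tight} if for each $\varepsilon>0$ there is a small set $C\subset G_j$ with $\mu_{\eta_i}(g_j\notin C)<\varepsilon$ for all $i$. A sequence $(\eta_m)$ is \emph{$j$-escaping} if $\mu_{\eta_m}(g_j\in C)\to0$ for every small set $C$. Here it suffices to use the closed small sets.

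\begin{lem}\label{descent}
Suppose that a model of $P$ contains an equicontinuous sequence $(\eta_m)$ of $P$-central unit vectors which is $j$-escaping for all $j\in I$. Then $P$ has a model of complexity at most
\[
\sum_{j\notin I}3^{n_j}+\sum_{j\in I}3^{n_j-1}.
\]
\end{lem}

\begin{proof}
Let $\zeta=(\eta_m)$ in the Hilbert space ultrapower $\cK^\omega$. By equicontinuity, the diagonal actions of $N$ on the left and right cyclic subspaces of $\zeta$ are normal. So they agree with the actions derived from $\Lambda\times\Lambda$, and $\zeta$ is $P$-central.

Put $\overline G=\prod_j\overline{G_j}$. The algebra $C(\overline G)$ and the bounded Borel functions on $X$ and on $Y$ act diagonally on $\cK^\omega$. Consider the vectors whose set functions on $X$ and on $Y$ are countably additive. They form a closed subspace, invariant under these algebras and under $\Lambda\times\Lambda$, which contains $\zeta$ by equicontinuity. Let $\cK'$ be the invariant subspace generated by $\zeta$. It is separable and carries commuting spectral measures on $X$, $\overline G$ and $Y$, hence a joint spectral measure on their product.

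This joint measure is covariant. Indeed, for $f\in C(\overline G)$, the operator $\ell(a)^*f\ell(a)$ is the diagonal action of $(x,z)\mapsto f(\alpha(a,x)z)$. Since $C(\overline G)$ is separable, this function is a uniform limit of functions $\sum_i1_{F_i}(x)f_i(z)$, where $(F_i)$ is a countable Borel partition and $(f_i)$ is bounded in $C(\overline G)$. For such functions the diagonal action agrees with the spectral integral, by countable additivity. The same argument applies on the right.

For $j\in I$, cover $G_j$ by countably many open subsets of $\overline{G_j}$ which meet $G_j$ in small sets. Each of them is $\mu_\zeta$-null, so $G_j$ is $\mu_\zeta$-null. Hence $\zeta$ has a nonzero component over a set $Z=\prod_jZ_j$, where each $Z_j$ is either $G_j$ or one of the sets in Proposition \ref{boundary}, and the second case occurs for all $j\in I$. This component is $P$-central because $Z$ is invariant.

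Restrict to $Z$ and push the spectral measure forward by the maps of Proposition \ref{boundary}(2), using the identity when $Z_j=G_j$. We obtain a $G^+$-system over spaces $X'=X\times Z_\ell$ and $Y'=Y\times Z_r$. The group $G^+$ has an open normal subgroup $G'$ of finite index which is a product of basic groups and satisfies the required bound. Applying Proposition \ref{boundary}(3) to one factor at a time shows that $X'\times G^+/K'$ is amenable for $\Lambda_1$.

It remains to replace $G^+$ by $G'$. Let $F=G^+/G'$, with a section $s:F\to G^+$. Tensor the Hilbert space with $\ell^2(F)$, and twist the left action by the regular representation of $F$. If $t\in F$ is the new coordinate, put $t'=g^{-1}t$. Then
\[
\big((x',t),\ s(t)^{-1}g\,s(t'),\ (y',t')\big)
\]
are the coordinates of a $G'$-system over $X'\times F$ and $Y'\times F$. We have $X'\times F\times G'/K'\cong X'\times G^+/K'$, and tensoring with a constant function on $F$ preserves central vectors. So this is a model of $P$.
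\end{proof}

\section{Tensor decompositions and the comultiplication}

\begin{thm}\label{comult}
Let $M=M_1\ot M_2$. There is a weakly coarse $M_1$-bimodule $\cK_1$ such that, for $\pi=\Ad(\cK_1\otimes L^2(M_2))$ and every $d\ge1$, the bimodule $\cH(\pi^{\otimes d})$ has a nonzero $M_2$-central vector.
\end{thm}

\begin{proof}
Choose a model of $M$ of least complexity and apply Lemma \ref{models}(3). The resulting model $\cK$ still has least complexity. In addition, each $M$-bimodule $(\cK^S)_{\rm nor}$ has the form $D(\cH)$.

Let $\xi$ be an $M$-central unit vector and put $H=\overline{\cL\xi}$. Since $a\xi x=ax\xi$ for $a\in\cL$ and $x\in M$, this is an $\cL$-$M$-bimodule. Any nonzero sub-bimodule is generated in the same way by the projection of $\xi$, which is again $M$-central. So we are free to replace $H$ by a nonzero sub-bimodule.

For $\eta\in H\otimes L^2(V_S)$, the family $\eta\,\cU(M)$ is equicontinuous with respect to $\cL\ot\mathcal B(L^2(V_S))$ and $\cR\otimes1$. For the first algebra this holds because it commutes with the right action. For the second, approximate $\eta$ by finite sums $\sum a_i\xi\otimes v_i$ with $a_i\in\cL$, and use $R(a_i\xi x)=a_ixR\xi$ for $R\in\cR$.

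\emph{Step 1: a dichotomy for each factor.} If an equicontinuous family in $\cK$ is $j$-tight or $j$-escaping, then so is its image under any fixed element of $\cL$ or $\cR$. For $\ell(a)$ and $r(b)$ this holds because the cocycles take values in a compact set outside a set of uniformly small mass. For functions on $X$ and $Y$ it is clear. The general case follows from Kaplansky's theorem and equicontinuity. Consequently
\[
H_{ij}=\{\eta\in H:\eta\,\cU(M_i)\text{ is $j$-tight}\}
\]
is a closed subspace invariant under $\cL$, under the right action of $M_i$, and under the right action of the other tensor factor. Shrinking $H$ finitely many times, we may assume that each $H_{ij}$ is $0$ or $H$. Put
\[
S_i=\{j\in J:H_{ij}=H\}.
\]

Choose strictly positive unit vectors $v_j\in L^2(V_j)$, and put $v_S=\bigotimes_{j\in S}v_j$ and $\varphi_S(g)=\langle\sigma_S(g)v_S,v_S\rangle$. The function $\varphi_{\{j\}}$ is positive and is bounded away from zero on every small set. For $x\in\cU(M)$ we have, in $\cK^S$,
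\begin{equation}\label{coef}
\big\langle x^*(\xi\otimes v_S)x,\ W_S(\xi\otimes v_S)\big\rangle
=\big\langle\xi x\otimes v_S,\ W_S(x\xi\otimes v_S)\big\rangle
=\int\varphi_S\,d\mu_{\xi x}.
\end{equation}
The closed convex hull of the vectors $x^*(\xi\otimes v_S)x$, $x\in\cU(M_i)$, lies in $H\otimes L^2(V_S)$, and its element of least norm is $M_i$-central. For $S=S_i$ the integrals in \eqref{coef} are bounded away from zero. Hence
\begin{equation}\label{central}
H\otimes L^2(V_{S_i})\subset\cK^{S_i}\text{ contains a nonzero $M_i$-central vector.}
\end{equation}

Conversely, let $\eta\in H\otimes L^2(V_j)$ be $M_i$-central in $\cK^{\{j\}}$. For a compact set $C\subset V_j$, let $p=1\otimes1_C$ and $q=W_{\{j\}}pW_{\{j\}}^*$. The projection $p$ commutes with the right action and $q$ commutes with the left action. Their product is supported where $g_j$ lies in the small set $C'=\{g:gC\cap C\ne\emptyset\}$. Since $\eta x=x\eta$ for $x\in\cU(M_i)$,
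\[
\mu_{\eta x}(g_j\notin C')\le\|(1-p)\eta\|^2+\|(1-q)\eta\|^2.
\]
The right side tends to zero as $C$ grows. So all slices of $\eta$ lie in $H_{ij}$, and $\eta=0$ unless $j\in S_i$.

Apply the convexity argument to the direct sum of the $\cK^{\{j\}}$ over $j\notin S_i$. As there is no central vector to be found, $\sum_{j\notin S_i}\int\varphi_{\{j\}}\,d\mu_{\xi x}$ has infimum zero on $\cU(M_i)$. Thus
\begin{equation}\label{escape}
\text{there are $x_m\in\cU(M_i)$ such that $(\xi x_m)$ is $j$-escaping for all $j\notin S_i$.}
\end{equation}

\emph{Step 2: $J$ is the disjoint union of $S_1$ and $S_2$.} Let $I=J\setminus(S_1\cup S_2)$. Take an $M_2$-central unit vector $\eta$ from \eqref{central}, and $x_m\in\cU(M_1)$ from \eqref{escape}. By Lemma \ref{models}(4), $\cK^{S_2}$ is a model of $M_2$. The vectors $\eta x_m$ are equicontinuous, and they are $M_2$-central because $M_1$ commutes with $M_2$. They are $j$-escaping for $j\in I$: this holds for the sequences $a\xi x_m$ with $a\in\cL$ by Step 1, and it follows for $\eta$ by approximation. By Lemma \ref{descent}, $M_2$ has a model of complexity at most
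\[
\sum_{j\in S_1\setminus S_2}3^{n_j}+\sum_{j\in I}3^{n_j-1}.
\]
The symmetric statement holds for $M_1$. Lemma \ref{models}(2) and minimality give
\[
\sum_{j\in J}3^{n_j}\le\sum_{j\in S_1\triangle S_2}3^{n_j}+\frac23\sum_{j\in I}3^{n_j}.
\]
This forces $I=S_1\cap S_2=\emptyset$.

\emph{Step 3: a weakly coarse bimodule.} Let $\mathcal T$ be the set of bounded maps $H\to\cK_{S_1}$ which intertwine $\cL$ and the right action of $M_1$. We claim that $\mathcal T\ne0$.

For $x\in\cU(M_1)$ put $\zeta_x=x(\xi\otimes v_{S_1})x^*$, now computed in $\cK_{S_1}$. As in \eqref{coef}, its inner product with $W_{S_1}^*(\xi\otimes v_{S_1})$ is $\int\varphi_{S_1}d\mu_{\xi x}$. So the closed convex hull of the $\zeta_x$ contains a nonzero $M_1$-central vector $\zeta$. For $a\in\cL$ we have
\[
\|(a\otimes1)\zeta_x\|\le\|ax\xi\|=\|a\xi x\|=\|a\xi\|,
\]
and the same bound holds for $\zeta$. Hence $a\xi\mapsto(a\otimes1)\zeta$ is a nonzero element of $\mathcal T$.

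The set $\mathcal T$ is stable under precomposition with the right action of $M_2$. So its joint kernel is a proper $\cL$-$M$-sub-bimodule of $H$. Replace $H$ by the orthogonal complement of this kernel. Then $S_1$ and $S_2$ are unchanged, and $\mathcal T$ separates the points of $H$.

By \eqref{central}, choose a nonzero $M_2$-central vector $\eta\in H\otimes L^2(V_{S_2})$, and put $\cK_1=\overline{M_1\eta M_1}$. For $T\in\mathcal T$, the map $T\otimes1$ intertwines $\cL\ot\mathcal B(L^2(V_{S_2}))$, which contains the left action on $\cK^{S_2}$. Since $J=S_1\sqcup S_2$, the maps $W_{S_1}T\otimes1$ are therefore $M_1$-bimodular from $\cK_1$ to $(\cK^J)_{\rm nor}$. They separate points, so $\cK_1$ embeds in a multiple of $(\cK^J)_{\rm nor}$. By Lemma \ref{models}(5), $\cK_1$ is weakly coarse.

Finally, $\eta$ lies in a bimodule of the form $D(\cH)$, and $\overline{M\eta M}\cong\cK_1\otimes L^2(M_2)$ by Lemma \ref{bimod}(1). Lemma \ref{double} completes the proof.
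\end{proof}

\section{Classification of tensor decompositions for linear groups}

\subsection{Centralizers}

Let $\mathcal C$ be the family of centralizers of subsets of $\Gamma$. It is closed under intersection and conjugation. Chains in $\mathcal C$ have bounded length. Indeed, $C\in\mathcal C$ is determined by its centralizer, hence by the linear spans of its images in the ambient matrix algebras.

\begin{lem}\label{power}
Let $M=M_1\ot M_2$ and $\Gamma_1\in\mathcal C$. Assume that $M_1\nprec A\rtimes C_\Gamma(h)$ for all $h\in\Gamma_1\setminus\{e\}$.
\begin{enumerate}
\item If $\cK_1$ is a weakly coarse $M_1$-bimodule and $\pi=\Ad(\cK_1\otimes L^2(M_2))$, then $\pi^{\otimes d}|_{\Gamma_1}$ is tempered for some $d\geq1$.
\item Every subfactor of $M_2\cap(A\rtimes\Gamma_1)$ is amenable.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $C\in\mathcal C$ be a nontrivial subgroup of $\Gamma_1$, and put $\Sigma=C_\Gamma(C)$. Choose $x_m\in\cU(M_1)$ witnessing $M_1\nprec A\rtimes\Sigma$. The element $x=(x_m)\in M^\omega$ is $M_2$-central, so Lemma \ref{bimod} gives $\cK_1\otimes L^2(M_2)\subset_w\overline{MxM}$. The latter space lies in the ultrapower of $L^2(M)\ominus L^2(A\rtimes\Sigma)$. Hence $\pi|_C$ is weakly contained in the conjugation representation of $C$ on $\bigoplus_{g\notin\Sigma}L^2(A)u_g$. This is a direct sum of representations induced from the groups $C\cap C_\Gamma(g)$, which are proper subgroups of $C$ and belong to $\mathcal C$.

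Now $\pi\otimes\operatorname{Ind}_C^{\Gamma_1}\rho\cong\operatorname{Ind}_C^{\Gamma_1}(\pi|_C\otimes\rho)$ for every representation $\rho$ of $C$. So this representation is weakly contained in a direct sum of representations induced from strictly smaller members of $\mathcal C$. Start with $C=\Gamma_1$ and the trivial $\rho$, and repeat. Representations induced from $\{e\}$ remain so after tensoring with $\pi$, and chains in $\mathcal C$ have bounded length. This proves (1).

(2) Take $\cK_1$ from Theorem \ref{comult} and $d$ from (1). By \eqref{fell} and Theorem \ref{exact}, $\cH(\pi^{\otimes d})$ is weakly coarse as a bimodule over $A\rtimes\Gamma_1$. It has a nonzero $M_2$-central vector, and the claim follows.
\end{proof}

\begin{lem}\label{minimal}
Let $M=M_1\ot M_2$, and let $\Gamma_1$ be minimal among the $\Sigma\in\mathcal C$ with $M_1\prec A\rtimes\Sigma$. Then the normalizer of $\Gamma_1$ has finite index. If $A=\C$, then $\Gamma_1$ is normal and is contained in every such $\Sigma$.
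\end{lem}

\begin{proof}
Apply Theorem \ref{known}(4) to the regular subalgebra $M_1$. By minimality, distinct conjugates of $\Gamma_1$ have orthogonal projections $z(\cdot)$. These have the same positive trace, so there are only finitely many conjugates.

If $A=\C$, then $z(\Gamma_1)$ commutes with a finite index subgroup of the icc group $\Gamma$, so $z(\Gamma_1)=1$. Thus $\Gamma_1$ has only one conjugate. Moreover $z(\Gamma_1\cap\Sigma)=z(\Sigma)$ for all $\Sigma$, and minimality gives the last assertion.
\end{proof}

\subsection{Group factors}

Suppose that $\Gamma$ has trivial amenable radical and that $\Sigma\le\Gamma$ is normal. Then $\Sigma$ also has trivial amenable radical, so it is icc or trivial. The elements of $\Gamma$ with finite $\Sigma$-conjugacy class form a normal subgroup which meets $\Sigma$ trivially, and which therefore centralizes $\Sigma$. Hence
\begin{equation}\label{comm}
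L(\Sigma)'\cap L(\Gamma)=L(C_\Gamma(\Sigma)),\quad\text{and this algebra is a factor.}
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
Take $A=\C$, let $\Gamma_1$ be as in Lemma \ref{minimal}, and put $\Gamma_2=C_\Gamma(\Gamma_1)$. Both subgroups are normal, $\Gamma_1\cap\Gamma_2=\{e\}$, and $\Gamma_1=C_\Gamma(\Gamma_2)$ because $\Gamma_1\in\mathcal C$.

By Theorem \ref{known}(1) and \eqref{comm}, $L(\Gamma_2)\prec M_2$. By Theorem \ref{known}(2), after an amplification and a unitary conjugation we may assume that $L(\Gamma_2)\subset M_2$; nothing is needed if $\Gamma_2$ is trivial. These changes do not affect the relations $M_1\prec L(\Sigma)$. Taking commutants gives $M_1\subset L(\Gamma_1)$. By Theorem \ref{known}(3),
\[
L(\Gamma_1)=M_1\ot B,\quad\text{where }B=M_2\cap L(\Gamma_1)\text{ is a factor.}
\]
For $h\in\Gamma_1\setminus\{e\}$, the group $C_\Gamma(h)$ does not contain $\Gamma_1$, so $M_1\nprec L(C_\Gamma(h))$. By Lemma \ref{power}(2), $B$ is amenable.

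Suppose that $B$ is infinite dimensional. Apply Lemma \ref{minimal} to the admissible group $\Gamma_1$ and the decomposition $L(\Gamma_1)=B\ot M_1$. We get a least centralizer $\Sigma$ in $\Gamma_1$ with $B\prec L(\Sigma)$. It is normal in $\Gamma_1$, and it is nontrivial because $B$ is diffuse. As above, it satisfies the hypothesis of Lemma \ref{power}. Since $L^2(B)$ is weakly coarse, part (1) of that lemma shows that a tensor power of $\Ad\ell^2(\Gamma_1)$ is tempered on $\Sigma$. This representation has a nonzero invariant vector, so $\Sigma$ is amenable. This contradicts the triviality of the amenable radical of $\Gamma_1$.

Thus $B$ is a matrix algebra. After one more amplification we have $M_1=L(\Gamma_1)$, and then $M_2=L(\Gamma_2)$ by \eqref{comm}. These algebras generate $L(\Gamma)$, so $\Gamma=\Gamma_1\times\Gamma_2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{upf}]
Since $\Gamma$ has trivial center, its direct factors lie in $\mathcal C$. So $\Gamma$ is a finite product of nontrivial directly indecomposable groups $\Gamma_i$, and each $L(\Gamma_i)$ is prime by Theorem \ref{main}. If $\Gamma=\Sigma\times\Sigma'$, every centralizer is the product of its intersections with $\Sigma$ and $\Sigma'$. Hence each $\Gamma_i$ lies in $\Sigma$ or in $\Sigma'$, and Theorem \ref{main} gives the last assertion.
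\end{proof}

\subsection{Crossed products}

\begin{proof}[Proof of Theorem \ref{crossed}]
Suppose that $M=M_1\ot M_2$. If $M_1\prec A\rtimes C_\Gamma(h)$ for some $h\ne e$, choose a minimal $\Sigma\in\mathcal C$ inside $C_\Gamma(h)$ with $M_1\prec A\rtimes\Sigma$. Its normalizer has finite index by Lemma \ref{minimal}, and its centralizer contains $h$. So $\Sigma$ is trivial and $M_1\prec A$. This is impossible, since no corner of a II$_1$ factor embeds in an abelian algebra.

Hence Lemma \ref{power}(2) applies with $\Gamma_1=\Gamma$, and $M_2$ is amenable. By symmetry so is $M_1$. Then $M$ and $\Gamma$ are amenable, a contradiction.

Now let $\Gamma$ be finitely generated and Zariski dense in a connected simple group $\mathbf G$ of adjoint type. A nontrivial subgroup whose normalizer has finite index has normal Zariski closure. It is therefore Zariski dense, and its centralizer is trivial.

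Suppose that $\Sigma$ is a nontrivial amenable normal subgroup. By the Tits alternative it is solvable-by-locally finite. Being Zariski dense, it has no nontrivial solvable normal subgroup, so it is locally finite. Torsion elements of a finitely generated linear group have bounded order, because their eigenvalues are roots of unity of bounded degree over a finitely generated field. Thus $\mathbf G$ has finite exponent, which is absurd since it contains a nontrivial torus.
\end{proof}

\begin{thebibliography}{GHW05}
\bibitem[AS82]{AS82} R. Alperin and P. Shalen, \emph{Linear groups of finite cohomological dimension}, Invent. Math. 66 (1982).
\bibitem[BDL17]{BDL17} U. Bader, B. Duchesne and J. L\'ecureux, \emph{Almost algebraic actions of algebraic groups and applications to algebraic representations}, Groups Geom. Dyn. 11 (2017).
\bibitem[BDV18]{BDV18} A. Brothier, T. Deprez and S. Vaes, \emph{Rigidity for von Neumann algebras given by locally compact groups and their crossed products}, Comm. Math. Phys. 361 (2018).
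\bibitem[Be90]{Be90} V. Berkovich, \emph{Spectral theory and analytic geometry over non-Archimedean fields}, Amer. Math. Soc., 1990.
\bibitem[BIP18]{BIP18} R. Boutonnet, A. Ioana and J. Peterson, \emph{Properly proximal groups and their von Neumann algebras}, arXiv:1809.01881.
\bibitem[BO08]{BO08} N. Brown and N. Ozawa, \emph{C$^*$-algebras and finite-dimensional approximations}, Amer. Math. Soc., 2008.
\bibitem[CdSS17]{CdSS17} I. Chifan, R. de Santiago and W. Sucpikarnon, \emph{Tensor product decompositions of II$_1$ factors arising from extensions of amalgamated free product groups}, Comm. Math. Phys. 364 (2018).
\bibitem[CTY26]{CTY26} I. Chifan, K. Toyosawa and Z. Yang, \emph{Relative biexactness for relative hyperbolic groups and some applications}, arXiv:2608.23991.
\bibitem[DHI16]{DHI16} D. Drimbe, D. Hoff and A. Ioana, \emph{Prime II$_1$ factors arising from irreducible lattices in products of rank one simple Lie groups}, arXiv:1611.02209.
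\bibitem[DP83]{DP83} C. De Concini and C. Procesi, \emph{Complete symmetric varieties}, in Lecture Notes in Math. 996, Springer, 1983.
\bibitem[Ef65]{Ef65} E. Effros, \emph{Transformation groups and C$^*$-algebras}, Ann. of Math. 81 (1965).
\bibitem[Ge98]{Ge98} L. Ge, \emph{Applications of free entropy to finite von Neumann algebras, II}, Ann. of Math. 147 (1998).
\bibitem[GGM14]{GGM14} O. Gabber, P. Gille and L. Moret-Bailly, \emph{Fibr\'es principaux sur les corps valu\'es hens\'eliens}, Algebr. Geom. 1 (2014).
\bibitem[GHW05]{GHW05} E. Guentner, N. Higson and S. Weinberger, \emph{The Novikov conjecture for linear groups}, Publ. Math. IH\'ES 101 (2005).
\bibitem[GK96]{GK96} L. Ge and R. Kadison, \emph{On tensor products of von Neumann algebras}, Invent. Math. 123 (1996).
\bibitem[HPV10]{HPV10} C. Houdayer, S. Popa and S. Vaes, \emph{A class of groups for which every action is W$^*$-superrigid}, Groups Geom. Dyn. 7 (2013); arXiv:1010.5077.
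\bibitem[IM19]{IM19} Y. Isono and A. Marrakchi, \emph{Tensor product decompositions and rigidity of full factors}, arXiv:1905.09974.
\bibitem[Io17]{Io17} A. Ioana, \emph{Rigidity for von Neumann algebras}, Proc. ICM 2018; arXiv:1712.00151.
\bibitem[Ke95]{Ke95} A. Kechris, \emph{Classical descriptive set theory}, Springer, 1995.
\bibitem[OA26]{OA26} OpenAI, \emph{Arithmeticity of twisted finite correspondences for lattices over local fields}, preprint, September 2026, github.com/openai/math.
\bibitem[OP03]{OP03} N. Ozawa and S. Popa, \emph{Some prime factorization results for type II$_1$ factors}, Invent. Math. 156 (2004).
\bibitem[Oz03]{Oz03} N. Ozawa, \emph{Solid von Neumann algebras}, Acta Math. 192 (2004).
\bibitem[Pe06]{Pe06} J. Peterson, \emph{$L^2$-rigidity in von Neumann algebras}, Invent. Math. 175 (2009).
\bibitem[Po83]{Po83} S. Popa, \emph{Orthogonal pairs of $*$-subalgebras in finite von Neumann algebras}, J. Operator Theory 9 (1983).
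\bibitem[Po03]{Po03} S. Popa, \emph{Strong rigidity of II$_1$ factors arising from malleable actions of w-rigid groups, I}, Invent. Math. 165 (2006).
\bibitem[PV09]{PV09} S. Popa and S. Vaes, \emph{Group measure space decomposition of II$_1$ factors and W$^*$-superrigidity}, Invent. Math. 182 (2010).
\bibitem[Su19]{Su19} W. Sucpikarnon, \emph{Classification of tensor decompositions for II$_1$ factors}, Ph.D. thesis, University of Iowa, 2019.
\bibitem[TD14]{TD14} R. Tucker-Drob, \emph{Invariant means and the structure of inner amenable groups}, Duke Math. J. 169 (2020).
\bibitem[Va08]{Va08} S. Vaes, \emph{Explicit computations of all finite index bimodules for a family of II$_1$ factors}, Ann. Sci. \'Ec. Norm. Sup\'er. 41 (2008).
\end{thebibliography}

\end{document}
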